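\documentclass[a4paper, reqno, 11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA*}{Theorem A}
\newtheorem*{thmB*}{Theorem B}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
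\newcommand{\del}{\operatorname{\partial Orb}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbT}{\mathbb{T}}
\newcommand{\mbX}{\mathbb{X}}
\newcommand{\mbY}{\mathbb{Y}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\et}{\mathrm{et}}

\begin{document}

\title[Ramified extensions and Hecke operators]{The linear AFL for quaternion algebras:\\ ramified extensions and Hecke operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove arithmetic fundamental lemma identities for $GL_n$ over a quaternion division algebra, unconditionally and for all $n$. The quadratic extension that defines the cycles may be unramified or, over a $p$-adic field with $p$ odd, ramified. The cycles may be moved by the correspondence of isogenies of any degree. The test functions are explicit, and there is no correction term. For unramified extensions of $p$-adic fields, we also extend the fundamental lemma of Hultberg--Mihatsch to the whole Hecke algebra.
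\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field, let $E/F$ be a quadratic extension, and let $n\geq 1$. The linear arithmetic fundamental lemma (AFL), see Q.~Li \cite{Li}, compares derivatives of Guo--Jacquet orbital integrals on $GL_{2n}(F)$ with intersection numbers of cycles of formal $O_E$-modules on Lubin--Tate space. Li verified it for $n\leq 2$ \cite{Li, Li4}, and the same range is known for its biquadratic variant \cite{HL, Li5}. Li--Mihatsch reduced non-basic isogeny classes to basic ones \cite{LM1}. They also proposed an arithmetic transfer conjecture for inner forms of $GL_{2n}$, which they proved for division algebras of degree $4$ \cite{LM2}.

This article is about the inner form $GL_n(B)$, where $B/F$ is the quaternion division algebra. Hultberg--Mihatsch \cite{HM} proved a fundamental lemma (FL) and an AFL for this group. Both results require $E/F$ to be unramified and concern only the unit element of the Hecke algebra. Their AFL is moreover conditional on the linear AFL. We remove this condition, allow ramified extensions, and include Hecke operators.

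We assume throughout that either $E/F$ is unramified, or $F$ is $p$-adic with $p$ odd. For $m\geq 0$, let $f_m$ be the indicator function of the matrices in $M_n(O_B)$ whose reduced norm has valuation $m$. Together with the central translations, these functions generate the Hecke algebra $\mcH$ of $GL_n(B)$ with respect to $GL_n(O_B)$. We define explicit functions $f'_m$ on $GL_{2n}(F)$ in \S\ref{ss:results}.

\begin{thmA*}[Fundamental Lemma, see Theorem \ref{thm:FL}]
For every $m\geq 0$, the function $f'_m$ is a transfer of $f_m$. If $F$ is $p$-adic and $E/F$ is unramified, then $\zeta*f'_0$ is a transfer of $\mathbf b(\zeta)$ for every $\zeta$ in the center of the Iwahori block of $GL_{2n}(F)$, where $\mathbf b$ is the natural surjection from this center onto $\mcH$.
\end{thmA*}

For the arithmetic statement, let $\mbY$ be a one-dimensional strict $O_E$-module of $O_E$-height $n$, not necessarily connected, and let $g$ be a $B$-linear quasi-automorphism of $O_B\otimes_{O_E}\mbY$. Consider the pairs $(Y,Y')$ in the Rapoport--Zink (RZ) space of $\mbY$ for which $g$ becomes an isogeny $O_B\otimes Y\to O_B\otimes Y'$ of degree $q^{2m}$. Let $\Int(g,m)$ be the length of this locus modulo a lattice in the stabilizer of $g$. For $m=0$, this is an intersection number on the regular RZ space of special $O_B$-modules.

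\begin{thmB*}[Arithmetic Fundamental Lemma, see Theorem \ref{thm:main}]
If $\gamma\in GL_{2n}(F)$ and $g$ are regular semi-simple and match, then for every $m\geq 0$,
$$\left.\frac{d}{ds}\right\vert_{s=0}\Orb(\gamma,f'_m,s)=\Int(g,m)\log(q).$$
If $\gamma$ matches no $g$ for any $\mbY$, then the derivative vanishes.
\end{thmB*}

The case of unramified $E/F$ and $m=0$ is the conclusion of \cite[Theorem B]{HM}, now without its hypothesis (Corollary \ref{cor:HM}). For ramified $E/F$, the closest earlier identities that we know of have $n=1$; they go back to Gross \cite{Gross}, see also Qiu \cite{Qiu}. We do not treat wildly ramified extensions or other Hasse invariants, and Theorem B covers the generators $f_m$ of $\mcH$ but not their products.

Our starting point is the observation from \cite{HM} that the intersection problem only involves linear and conjugate-linear isogenies of $O_E$-modules. We show that the locus where a conjugate-linear isogeny lifts is, as a cycle, a sum of Hecke correspondences composed with powers of Frobenius. As with the congruence relation in \cite[Chapter VII]{FC}, this is checked on the ordinary locus. We then compute the resulting fixed point numbers as integrals of resultants, adapting the infinite level method of \cite{Li}. Finally, we prove that the inverse resultant is the kernel of the logarithmic derivative of the Godement--Jacquet $\gamma$-factor. For $n=1$ this is Burnol's conductor operator \cite{Burnol}. The first part of Theorem A follows from base change, as in Guo's work \cite{Guo}. For the second part we use the Fourier transform on matrices. Mao--Wan \cite{MW} have used that transform to prove a Hecke algebra FL for a different comparison.

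\section{Statement of Results}

We follow the conventions of \cite[\S2]{HM}, with two changes that are needed for ramified $E/F$. They concern the character in \S\ref{ss:orb} and the space $\mcN$ in \S\ref{ss:int}.

\subsection{Regular semi-simple orbits}
Let $D$ be a central simple $F$-algebra of degree $2n$ that contains, and is free over, an \'etale quadratic $F$-algebra with centralizer $C$. Write $g\in D^\times$ as the sum $g_++g_-$ of its linear and conjugate-linear parts. If $g_+$ is invertible, put $z_g=g_+^{-1}g_-$ and let $\Inv(g;T)$ be the monic square root of the reduced characteristic polynomial of $z_g^2$. Then
\begin{equation}\label{eq:nrd}
\Nrd(g)=\Nrd(g_+)\Inv(g;1).
\end{equation}
The element $g$ is regular semi-simple if $g_+$ and $g_-$ are invertible and $\Inv(g)$ is separable. In that case $\Inv(g)$ determines the orbit $C^\times gC^\times$, and the stabilizer is $L_g^\times$ with $L_g=F[z_g^2]$, see \cite[\S1]{Guo} and \cite[\S2]{LM2}. For a product of two such algebras we multiply the invariants and require the product to be separable. Regular semi-simple elements \emph{match} if they have the same invariant.

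\subsection{Setting and notation}
Let $\pi$, $q$, $v$ and $|\cdot|$ be a uniformizer, the residue cardinality, the valuation and the absolute value of $F$. Let $a\mapsto\bar a$ be the conjugation of $E/F$ and $\eta$ the associated character of $F^\times$. We consider two cases.
\begin{itemize}
\item[(U)] $E/F$ is unramified and $F$ is arbitrary. We put $\varpi=\nu=\pi$.
\item[(R)] $E/F$ is ramified and $F$ is $p$-adic with $p$ odd. We choose a uniformizer $\varpi$ of $E$ with $\bar\varpi=-\varpi$, and a non-square $\nu\in O_F^\times$.
\end{itemize}
In both cases $O_B=O_E\oplus O_Ej$ with $ja=\bar aj$ and $j^2=\nu$. Put
$$(G',H')=(GL_{2n}(F),\,GL_n(F\times F)),\qquad (G,H)=(GL_n(B),\,GL_n(E)).$$
We also write $G_n=GL_n(F)$, $K=GL_n(O_F)$ and $K_E=GL_n(O_E)$. On all these groups, and on tori, we use the Haar measure that gives maximal compact subgroups volume $1$. For a function on a group, $\phi^\vee(g)=\phi(g^{-1})$. We write $\Res(x,x')$ for the resultant of the characteristic polynomials of $x$ and $x'$.

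\subsection{Orbital integrals}\label{ss:orb}
For regular semi-simple $\gamma\in G'$ and $g\in G$, define
$$\Orb(\gamma,f',s)=\int_{\frac{H'\times H'}{L_\gamma^\times}}(f'\Omega_s)(h_1^{-1}\gamma h_2)\,d(h_1,h_2),\qquad \Orb(g,f)=\int_{\frac{H\times H}{L_g^\times}}f(h_1^{-1}gh_2)\,d(h_1,h_2),$$
with the transfer factor
$$\Omega_s\begin{pmatrix}a&b\\c&d\end{pmatrix}=\eta(\det(cd))\,\left|\frac{\pi^n\det(cd)}{\det(ab)}\right|^s.$$
So the character on $H'\times H'$ is $|h_1|^{2s}\eta(\det h_2)$, where $|(a,b)|=|\det(ab^{-1})|$, in place of $|h_1h_2|^s\eta(\det h_2)$ in \cite{HM}. We write $\del(\gamma,f')$ for the derivative at $s=0$. We call $f'$ a \emph{transfer} of $f$ if $\Orb(\gamma,f',0)$ equals $\Orb(g,f)$ whenever $\gamma$ matches $g\in G$, and vanishes if there is no such $g$.

\subsection{Intersection numbers}\label{ss:int}
Let $\breve F$ be the completed maximal unramified extension of $F$, with residue field $\mbF$, and similarly for $\breve E$. Let $\mbY$ be a strict $\pi$-divisible $O_F$-module over $\mbF$ of dimension $1$ and height $2n$ with an $O_E$-action. Let $\mbY=\mbY^\circ\times\mbY^\et$ be its connected-\'etale decomposition.

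Let $\mcN$ be the formal scheme over $O_{\breve F}$ that classifies one-dimensional strict $O_F$-modules $Y$ with an $O_E$-action and an $O_E$-linear quasi-isogeny from $\mbY$ over the special fiber. We do not prescribe the homomorphism through which $O_E$ acts on $\Lie(Y)$. The space $\mcN$ is a disjoint union of copies of $\Spf O_{\breve E}[\![u_1,\ldots,u_{n-1}]\!]$. In case (U) it has two parts, one for each embedding $E\to\breve F$, and the space in \cite{HM} is one of them.

Put $\mbX=O_B\otimes_{O_E}\mbY$ and $G_\mbY=\End^0_B(\mbX)^\times$. The action of $E$ on $\mbY$ embeds $E$ into $\End^0_B(\mbX)$, so the elements of $G_\mbY$ have invariants.

\begin{defn}
Let $g\in G_\mbY$ be regular semi-simple and let $m\geq0$. Let $\mcI(g,m)\subseteq\mcN\times_{O_{\breve F}}\mcN$ be the locus of pairs $(Y,Y')$ such that $g$ lifts to an isogeny $O_B\otimes_{O_E}Y\to O_B\otimes_{O_E}Y'$ of degree $q^{2m}$. Let $\Gamma\subset L_g^\times$ be generated by one uniformizer in each factor of $L_g$. Put
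$$\Int(g,m)=\len_{O_{\breve F}}\big(\mathcal O_{\Gamma\backslash\mcI(g,m)}\big).$$
\end{defn}

Let $\mcM$ be the RZ space of special $O_B$-modules for $\mbX$, which is regular of dimension $2n$ \cite[Proposition 4.13]{LM2}. The Serre tensor construction $\mcN\to\mcM$ is a monomorphism, as one sees from \eqref{eq:g} below with $g=1$. The locus $\mcI(g,0)$ is the intersection of $\mcN$ with its translate by $g$. Since $\mcN$ is regular of dimension $n$, the length $\Int(g,0)$, once known to be finite, is the usual intersection number.

\subsection{FL and AFL}\label{ss:results}
Let $f_m$ be the indicator function of $\{g\in M_n(O_B)\mid v(\Nrd g)=m\}$. In case (U), let $f'_m$ be the indicator function of
$$\left\{\gamma\in\begin{pmatrix}M_n(O_F)&\pi M_n(O_F)\\M_n(O_F)&M_n(O_F)\end{pmatrix}\ \middle|\ v(\det\gamma)=m\right\}.$$
In case (R), for $0\leq r\leq n$, divide $a\in M_n(F)$ into blocks $a_{11},a_{12},a_{21},a_{22}$ according to $n=(n-r)+r$. Let $\mathfrak p_r\subseteq M_n(O_F)$ be the order defined by $a_{21}\equiv0$ mod $\pi$, and let $K_r=\mathfrak p_r^\times$. Define functions on $M_n(F)$ by
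$$\begin{aligned}
\Phi_r(a)&=\eta(\det a_{22})&&\text{if $a\in\mathfrak p_r$ and $a_{22}\in GL_r(O_F)$},\\
\Psi_r(a)&=\eta(\det a_{11})&&\text{if $a\in\mathfrak p_r$ and $a_{11}\in GL_{n-r}(O_F)$},
\end{aligned}$$
and by zero elsewhere. With $\lambda_r=\diag(\pi1_{n-r},1_{n+r})\in H'$, put
\begin{equation}\label{eq:test}
\begin{gathered}
f'_m(\gamma)=\sum_r f'_{m,r}(\lambda_r^{-1}\gamma),\\
f'_{m,r}\begin{pmatrix}a&b\\c&d\end{pmatrix}=[K:K_r]^4\,\Phi_r(a)\Phi_r(\nu^{-1}b)\Psi_r(c)\Psi_r(d)\cdot1_{v(\det)=m}.
\end{gathered}
\end{equation}
Formula \eqref{eq:test} also covers case (U) if there we only allow $r=0$ and set $\Phi_0=\Psi_0=1_{M_n(O_F)}$ and $\lambda_0=1$.

The center of the Iwahori block of $G'$ is $\mathfrak z=\mbC[X_1^{\pm1},\ldots,X_{2n}^{\pm1}]^{S_{2n}}$. The action on the spherical vector of $(\chi_1\circ\Nrd)\times\dots\times(\chi_n\circ\Nrd)$, with $t_i=\chi_i(\pi)$, identifies $\mcH$ with $\mbC[t_1^{\pm1},\ldots,t_n^{\pm1}]^{S_n}$. Define $\mathbf b:\mathfrak z\to\mcH$ by
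$$\mathbf b(\zeta)=\zeta(q^{1/2}t_1,q^{-1/2}t_1,\ldots,q^{1/2}t_n,q^{-1/2}t_n).$$
Its image contains all power sums and $(t_1\cdots t_n)^{-2}$, so $\mathbf b$ is surjective.

\begin{thm}[Fundamental Lemma]\label{thm:FL}
\begin{enumerate}
\item For every $m\geq0$, the function $f'_m$ is a transfer of $f_m$.
\item In case \textup{(U)} with $F$ of characteristic $0$, the function $\zeta*f'_0$ is a transfer of $\mathbf b(\zeta)$ for every $\zeta\in\mathfrak z$.
\end{enumerate}
\end{thm}

\begin{thm}[Arithmetic Fundamental Lemma]\label{thm:main}
The lengths $\Int(g,m)$ are finite. For every $m\geq0$ and every regular semi-simple $\gamma\in G'$,
$$\del(\gamma,f'_m)=\begin{cases}\Int(g,m)\log(q)&\text{if $\gamma$ matches $g\in G_\mbY$ for some $\mbY$,}\\0&\text{otherwise.}\end{cases}$$
\end{thm}

\begin{cor}\label{cor:HM}
For Hasse invariant $1/2$, \cite[Conjecture 2.8]{HM} holds for all $n$ and all $F$.
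\end{cor}

\section{Fundamental Lemma}

In this section we express all orbital integrals through the ordinary orbital integrals
$$\Orb(x,\phi)=\int_{F[x]^\times\backslash G_n}\phi(h^{-1}xh)\,dh$$
on $G_n$, and we compute the traces of the functions $\phi$ that occur. Functions with the same traces on all tempered representations have the same regular semi-simple orbital integrals. This is Kazhdan's density theorem \cite{Kaz} in characteristic $0$. In positive characteristic we only need it for spherical functions, where it follows from the Satake isomorphism.

\subsection{Orbital integrals on $G'$}
The letter $\tau$ always denotes an irreducible tempered representation of $G_n$, and $\eta\tau$ is its twist by $\eta\circ\det$. We call $\tau$ \emph{relevant} if $\tau=\chi_1\times\dots\times\chi_n$ with all $\chi_i\circ\Nm_{E/F}$ unramified. In that case, let $r(\tau)$ be the number of ramified $\chi_i$, which is the conductor of $\tau$, and put
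$$Z(\tau,w)=\prod_{\chi_i\text{ unramified}}\big(1-q^{(n-1)/2}\chi_i(\pi)w\big)^{-1}.$$
Let $\omega_r$ be the character $a\mapsto\eta(\det a_{22})$ of $K_r$, and let $e_r$ be the projector onto its eigenspace. In case (U), $K_0=K$ and $\omega_0=1$.

\begin{lem}\label{lem:zeta}
The projector $\tau(e_r)$ has rank one if $\tau$ is relevant with $r(\tau)=r$, and is zero otherwise. As power series in $w$,
$$\begin{aligned}
{}[K:K_r]\int_{G_n}\Phi_r(a)\,\tau(a)\,w^{v(\det a)}\,da&=Z(\tau,w)\,\tau(e_r),\\
[K:K_r]\int_{G_n}\Psi_r(a)\,\eta(\det a)\,\tau(a)\,w^{v(\det a)}\,da&=Z(\eta\tau,w)\,\tau(e_r).
\end{aligned}$$
\end{lem}
\begin{proof}
Case (U) is the unramified computation of \cite{GJ}, so consider case (R). Let $P$ be the upper triangular parabolic of type $(n-r,r)$. By \cite[Proposition 6.7]{MP}, the $\omega_r$-eigenspace in $\tau$ is isomorphic to the $\omega_r$-eigenspace of $GL_{n-r}(O_F)\times GL_r(O_F)$ in the Jacquet module along $P$. If it is non-zero, then $\tau=\tau_1\times\tau_2$, where $\tau_1$ and $\eta\tau_2$ have unramified characters as cuspidal support. The only subquotient of the Jacquet module in the block of $\tau_1\otimes\tau_2$ is $\tau_1\otimes\tau_2$ itself. So the eigenspace is non-zero exactly if $\tau_1$ and $\eta\tau_2$ are spherical. It is then spanned by a function in the induced model with support $PK_r$.

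The function $\Phi_r$ transforms by $\omega_r$ on both sides, so the first integral is a multiple of $\tau(e_r)$. Its support is the disjoint union of the cosets $\begin{psmallmatrix}a'&b'\\0&1\end{psmallmatrix}K_r$. Here $a'$ is integral and taken modulo $GL_{n-r}(O_F)$, and $b'$ is integral and taken modulo $a'$, which leaves $|\det a'|^{-r}$ choices. The square root of the modulus character is $|\det a'|^{r/2}$. Evaluating at the identity in the induced model, we find that the multiple is the eigenvalue of
$$\int_{M_{n-r}(O_F)}|\det a'|^{-r/2}\,\tau_1(a')\,w^{v(\det a')}\,da'$$
on the spherical vector. This is $Z(\tau,w)$.

The order $\mathfrak p_r$ is the stabilizer of a chain of two lattices. Exchanging their roles turns $\Psi_r$ into $\Phi_{n-r}$, so the second identity is the first one for $\eta\tau$.
\end{proof}

To a regular semi-simple invariant $\delta$ and an integer $m$ we attach
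\begin{equation}\label{eq:xkl}
x\in G_n\ \text{ with }\ \mathrm{char}(\nu x)=\delta,\qquad k=m-v(\delta(1)),\qquad l=k+v(\det x).
\end{equation}

\begin{prop}\label{prop:Gprime}
There are functions $\phi_{k,l}(s)\in C_c^\infty(G_n)[q^{\pm s}]$, supported on $v(\det)=l-k$ and zero unless $k,l\geq0$, such that
$$\Orb(\gamma,f'_m,s)=\Orb(x,\phi_{k,l}(s))$$
for the triple $(x,k,l)$ attached to $\Inv(\gamma)$ and $m$. They act by zero on $\tau$ unless $\tau$ is relevant, and then
\begin{multline}\label{eq:trace}
\sum_{k,l}\tr\tau(\phi_{k,l}(s))\,u^kw^l\\=q^{(r(\eta\tau)-r(\tau))s}\,Z(\tau^\vee,q^su)\,Z(\eta\tau^\vee,q^{-s}u)\,Z(\tau,q^sw)\,Z(\eta\tau,q^{-s}w).
\end{multline}
\end{prop}
\begin{proof}
We may take $\gamma=\begin{psmallmatrix}1&\nu x\\1&1\end{psmallmatrix}$. Write $h_2=(h,h')$ and $h_1^{-1}\gamma h_2=\begin{psmallmatrix}a&\nu b\\c&d\end{psmallmatrix}$. Then $a^{-1}bd^{-1}c=h^{-1}xh$, and for fixed $h$ the triple $(a,c,d)$ runs through $G_n^3$ with its Haar measure. Hence the orbital integral of any $f'$ at $\gamma$ is the orbital integral at $x$ of the push-forward of $f'\Omega_s$ along $(a,b,c,d)\mapsto a^{-1}bd^{-1}c$. By \eqref{eq:nrd}, the condition $v(\det)=m$ on the orbit means $v(\det ad)=k$ and $v(\det bc)=l$.

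So we let $\phi_{k,l}(s)$ be the coefficient of $u^kw^l$ in
$$\sum_r\epsilon_r(s)\,\Phi_r(q^su)^\vee*\Phi_r(q^sw)*(\eta\Psi_r)(q^{-s}u)^\vee*(\eta\Psi_r)(q^{-s}w),$$
where $\Phi(w)$ stands for $[K:K_r]\,\Phi\cdot w^{v(\det)}$. In case (U), the factor $|\pi^n|^s$ in $\Omega_s$ cancels against $\det(\nu)$, and $\epsilon_0=1$. In case (R), the translation by $\lambda_r$ contributes $q^{2(n-r)s}$, and $\epsilon_r(s)=q^{(n-2r)s}$. Lemma \ref{lem:zeta} for $\tau$ and for $\tau^\vee$ gives the remaining claims.
\end{proof}

We abbreviate $\phi_{k,l}=\phi_{k,l}(0)$. For any regular semi-simple $x\in G_n$ we put
$$O_k(x,s)=\Orb\big(x,\phi_{k,\,k+v(\det x)}(s)\big).$$

\subsection{Orbital integrals on $G$}\label{ss:G}
For $y\in H$ with $y\bar y$ conjugate to a regular semi-simple $x\in G_n$, let
$$\Orb^\sigma(y,f)=\int_{F[y\bar y]^\times\backslash H}f(h^{-1}y\bar h)\,dh.$$
Functions $\phi\in C_c^\infty(G_n)$ and $f\in C_c^\infty(H)$ are \emph{associated} if $\Orb(x,\phi)=\Orb^\sigma(y,f)$ for all such pairs, and $\Orb(x,\phi)=0$ if $x$ is not a norm. In this case the Weyl integration formulas give, for every locally constant class function $\Theta$,
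\begin{equation}\label{eq:weyl}
\int_Hf(y)\,\Theta(y\bar y)\,dy=\int_{G_n}\phi(x)\,\Theta(x)\,dx.
\end{equation}
We use the following results on the base change $\tau\mapsto\tau_E$.
\begin{itemize}
\item[(BC1)] In case (U), spherical functions $\phi$ and $f$ are associated if $\tr\tau(\phi)=\tr\tau_E(f)$ for all unramified $\tau$. See \cite[Chapter 1, Theorem 4.5]{AC}, and \cite{HeL} in positive characteristic.
\item[(BC2)] In characteristic $0$, arbitrary $\phi$ and $f$ are associated if and only if $\tr\tau(\phi)=\tr(\tau_E(f)I)$ for all $\tau$. Here $I$ is the Whittaker normalized action of the Galois conjugation. This follows from \cite[Chapter 1, Proposition 3.1 and Theorem 6.2]{AC} and density.
\end{itemize}
The representation $\tau_E$ is spherical exactly if $\tau$ is relevant. In that case $I$ fixes the spherical vector, because Galois conjugation on the induced model preserves the Jacquet integral.

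Let $\sfT_k$ be the indicator function of $\{h\in M_n(O_E)\mid v(\Nm\det h)=k\}$. For relevant $\tau$, we have $\sum_k\tr\tau_E(\sfT_k)w^k=Z(\tau,w)Z(\eta\tau,w)$. Comparing with \eqref{eq:trace}, we obtain that
\begin{equation}\label{eq:assoc}
\phi_{k,l}\ \text{ and }\ \sfT_k^\vee*\sfT_l\ \text{ are associated.}
\end{equation}

Every regular semi-simple orbit in $G$ contains an element $g=1+yj$, whose invariant is $\mathrm{char}(\nu y\bar y)$. Writing $h_1^{-1}gh_2=a+bj$, we have $a^{-1}b=h_2^{-1}y\bar h_2$. So $\Orb(g,f)$ is the twisted orbital integral at $y$ of the push-forward of $f$ along $a+bj\mapsto a^{-1}b$. With \eqref{eq:nrd} and \eqref{eq:xkl}, this gives
\begin{equation}\label{eq:G}
\Orb(g,f_m)=\Orb^\sigma(y,\sfT_k^\vee*\sfT_l).
\end{equation}

\subsection{Vanishing orders}
Let $x\in G_n$ be regular semi-simple, and let $x_i$ be its components in the field factors $L_i$ of $F[x]$. Let $\ord(x)$ be the number of $i$ with $\eta(\Nm_{L_i/F}x_i)=-1$.

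\begin{lem}\label{lem:vanishing}
We have $O_k(x,-s)=\eta(\det x)\,O_k(x,s)$. If $x=(x_1,x_2)\in G_{n_1}\times G_{n_2}$, then
\begin{equation}\label{eq:descent}
O_k(x,s)=|\Res(x_1,x_2)|^{-1}\sum_{k_1+k_2=k}q^{n_2k_1+n_1k_2}\,O_{k_1}(x_1,s)\,O_{k_2}(x_2,s).
\end{equation}
The derivative of $O_k(x,s)$ at $s=0$ vanishes unless $\ord(x)=1$.
\end{lem}
\begin{proof}
Replacing $s$ by $-s$ in \eqref{eq:trace} has the same effect as replacing $\tau$ by $\eta\tau$, which gives the first identity.

By parabolic descent, $\Orb(x,\phi)$ is $|\Res(x_1,x_2)|^{-1}|\det x_1|^{n_2/2}|\det x_2|^{n_1/2}$ times the orbital integral of the constant term of $\phi$. The trace of the constant term on $\tau_1\otimes\tau_2$ is the trace of $\phi$ on $\tau_1\times\tau_2$, and
$$Z(\tau_1\times\tau_2,w)=Z(\tau_1,q^{n_2/2}w)\,Z(\tau_2,q^{n_1/2}w).$$
So the constant term of $\phi_{k,l}(s)$ may be replaced by the sum of the functions
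$$q^{n_2(k_1+l_1)/2+n_1(k_2+l_2)/2}\,\phi_{k_1,l_1}(s)\otimes\phi_{k_2,l_2}(s),\qquad k_1+k_2=k,\quad l_1+l_2=l.$$
Only the terms with $l_i-k_i=v(\det x_i)$ contribute, which proves \eqref{eq:descent}.

It follows that $O_k(x,s)$ vanishes to order at least $\ord(x)$ at $s=0$, and that it is even if $\ord(x)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:FL}}
Part (1) is the combination of Proposition \ref{prop:Gprime}, \eqref{eq:assoc} and \eqref{eq:G}.

For part (2), let $f'$ and $f$ be Schwartz functions on $M_{2n}(F)$ and $M_n(B)$. Their restrictions to the sets $v(\det)=m$ and $v(\Nrd)=m$ have compact support in $G'$ and $G$. We call these the parts of degree $m$, and write $f'\sim f$ if the part of $f'$ is a transfer of the part of $f$ in every degree. Consider the Laurent series
$$\begin{aligned}
S(f',\tau;u,w)&=\tr\int_{G_n^4}f'\begin{pmatrix}a&\pi b\\c&d\end{pmatrix}\eta(\det cd)\,\tau(a^{-1}bd^{-1}c)\,u^{v(\det ad)}w^{v(\det bc)},\\
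S(f,\tau;u,w)&=\tr\int_{H^2}f(a+bj)\,\tau_E(a^{-1}b)I\,u^{v(\Nm\det a)}w^{v(\Nm\det b)}.
\end{aligned}$$
By the push-forward descriptions above and (BC2), $f'\sim f$ holds if and only if $S(f',\tau)=S(f,\tau)$ for all $\tau$. Elements $x$ with eigenvalue $\pi^{-1}$ do not occur in \eqref{eq:xkl}, but this is harmless because orbital integrals are locally constant.

\emph{Step 1: Fourier transform.} Fix an additive character $\psi$ of conductor $O_F$, and define Fourier transforms with the reduced trace pairings. In the above coordinates these pairings are
$$\tr(aa'+dd')+\pi\tr(bc'+cb')\qquad\text{and}\qquad\mathrm{Tr}_{E/F}\tr(aa'+\pi b\bar b').$$
Apply the functional equation \cite[Theorem 3.3]{GJ} in each matrix variable. On the split side it replaces $\eta(\det cd)\tau(a^{-1}bd^{-1}c)$ by $\eta(\det bd)\tau(ac^{-1}db^{-1})$. On the quaternionic side it replaces $a^{-1}b$ by $a\bar b^{-1}$, which inverts the conjugacy class of the norm. We obtain identities of rational functions
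$$\begin{aligned}
S(\widehat{f'},\tau;u,w)&=\Gamma'(\tau;u,w)\,S(f',\tau^\vee;q^{-n}/u,-q^{-n}/w),\\
S(\widehat f,\tau;u,w)&=\Gamma(\tau;u,w)\,S(f,\tau^\vee;q^{-n}/u,q^{-n}/w).
\end{aligned}$$
Up to constants, $\Gamma'$ is the product of the $\gamma$-factors of $\tau,\eta\tau$ for $\psi$ and of $\tau^\vee,\eta\tau^\vee$ for $\psi(\pi\,\cdot)$, and $\Gamma$ is the corresponding product for $\tau_E$ and $\tau_E^\vee$. By \cite[Chapter 1, Proposition 6.9]{AC}, the ratio $C=\Gamma'/\Gamma$ is a non-zero constant independent of $\tau$. The series $S(f,\tau)$ is even in $w$. Hence $f'\sim f$ implies $\widehat{f'}\sim C\widehat f$.

\emph{Step 2: Inversion.} Let $f'\sim f$ be of degree $m$. Inversion preserves invariants, and Jacobi's formula for complementary minors gives
$$\Omega_0(\gamma^{-1})=\eta(\det ad)\,\Omega_0(\gamma)=(-1)^k\,\Omega_0(\gamma)$$
with $k$ as in \eqref{eq:xkl}. If $k$ is odd, then the orbital integral of $f$ vanishes by \eqref{eq:nrd}, hence so does that of $f'$. Therefore $f'^\vee\sim f^\vee$.

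\emph{Step 3: The center.} Let $\psi_e$ be the degree $e$ part of $\psi$ composed with the reduced trace, on either group. The degree $m+e$ part of the Fourier transform of $f^\vee$ is $q^{2nm}\,\psi_e*f$, up to a constant that only depends on the measures, and likewise for $f'$. So there is a constant $C'\neq0$ such that $f'\sim f$ implies $\psi_e*f'\sim C'\psi_e*f$ for all $e\in\mbZ$.

By the functional equation on $M_{2n}(F)$, the series $\sum_e\psi_ew^e$ acts on the Iwahori block by a multiple of the inverse $\gamma$-factor. This is a constant times $w^{-2n}$ times
$$\sum_{e\geq0}\zeta_ew^e:=(X_1\cdots X_{2n})^{-1}\prod_{i=1}^{2n}\frac{1-q^{n+1/2}X_iw}{1-q^{n-1/2}X_iw}.$$
The $\gamma$-factors on $M_n(B)$ are multiplicative, and that of $\chi\circ\Nrd$ agrees up to sign with that of $\chi|\cdot|^{1/2}\times\chi|\cdot|^{-1/2}$ \cite[\S\S3--4]{GJ}. So on $\mcH$ the series acts by a constant times $w^{-2n}\sum_e\mathbf b(\zeta_e)w^e$.

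Thus there is a constant $C''$ with the following property. If $f'$ lies in the Iwahori block, $f\in\mcH$ and $f'\sim f$, then $\zeta_e*f'\sim C''\mathbf b(\zeta_e)*f$ for all $e$. Both $\zeta_0$ and $\mathbf b(\zeta_0)$ are the translation by the central element $\pi^{-1}$, which does not change orbital integrals. As those of $f_0$ do not all vanish, $C''=1$. Taking the logarithm of the series shows that the $\zeta_e$ and $\zeta_0^{-1}$ generate all power sums, hence $\mathfrak z$. Part (2) now follows from $f'_0\sim f_0$.\qed

\section{Arithmetic Fundamental Lemma}

We first translate $\mcI(g,m)$ into a lifting problem for two isogenies (\S\ref{ss:moduli}). For connected $\mbY$, we express its length by integrals of resultants (\S\ref{ss:congruence} and \S\ref{ss:fixed}), which we then convert into orbital integrals (\S\ref{ss:kernel}). A factorization (\S\ref{ss:factor}) takes care of the \'etale part.

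\subsection{Description of $\mcI(g,m)$}\label{ss:moduli}
As in \cite[\S4.1]{HM}, the decomposition $\mbX=\mbY\oplus j\mbY$ allows us to write
\begin{equation}\label{eq:g}
g=\begin{pmatrix}\alpha&\nu\beta\\\beta&\alpha\end{pmatrix},
\end{equation}
where $\alpha,\beta\in\End^0_F(\mbY)$ are $E$-linear and $E$-conjugate linear, respectively. Clearly $g$ lifts to a homomorphism $O_B\otimes Y\to O_B\otimes Y'$ if and only if $\alpha$ and $\beta$ lift to homomorphisms $Y\to Y'$.

Let $g$ be regular semi-simple, put $z=\alpha^{-1}\beta$, and let $(x,k,l)$ be attached to $\Inv(g)$ and $m$. Since $z_g^2=\nu z^2$, the reduced characteristic polynomial of $z^2$ over $E$ is that of $x$. We define the height of a quasi-isogeny as $\log_q$ of its degree. Then $z$ has height $v(\det x)$ and $1+z_g$ has height $2v(\Inv(g;1))$. Hence
\begin{equation}\label{eq:I}
\mcI(g,m)=\{(Y,Y')\mid\text{$\alpha$ and $\beta$ lift to isogenies $Y\to Y'$ of heights $k$ and $l$}\}.
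\end{equation}

\begin{lem}\label{lem:match}
The invariant $\mathrm{char}(\nu x)$ comes from some $G_\mbY$ if and only if $\ord(x)=1$. In this case, the component of $x$ that belongs to $\mbY^\circ$ is elliptic with $\eta(\det)=-1$.
\end{lem}
\begin{proof}
The algebra generated by $E$ and $z$ is the product of the quaternion algebras $(E\otimes_FL_i,x_i)$ over the fields $L_i$. The $i$-th one is split exactly if $\eta(\Nm_{L_i/F}x_i)=1$. Such a product, with center of degree $n'$, embeds into $M_{2n'}(F)$ exactly if all factors are split. It embeds into a central division algebra of degree $2n'$ exactly if it consists of one non-split factor. By Skolem--Noether, the embedding can be made to extend a given embedding of $E$. Now $\End^0_F(\mbY^\circ)$ is a division algebra and $\End^0_F(\mbY^\et)$ is split.
\end{proof}

\begin{lem}\label{lem:degree}
Let $\mbY$ have $O_E$-height $n_1$, and let $z$ be a conjugate-linear quasi-automorphism of $\mbY$. Let $y$ be a conjugate-linear automorphism of $E^{n_2}$ with $\Res(z^2,y^2)\neq0$. Then $t\mapsto t-zty^{-1}$ is a quasi-isogeny of $\Hom_{O_E}(O_E^{n_2},\mbY)$ of degree $|\det y^2|^{n_1}\,|\Res(z^2,y^2)|^{-1}$.
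\end{lem}
\begin{proof}
The map $u(t)=zty^{-1}$ is conjugate-linear, so $1-u$ and $1+u$ are conjugate under a non-zero element of $E$ of trace $0$. Their product $1-u^2$ is $E$-linear. Its eigenvalues are $1-\xi/\upsilon$, where $\xi$ and $\upsilon$ are eigenvalues of $z^2$ and $y^2$. So its degree is $\prod|1-\xi/\upsilon|^{-2}$, the square of the stated number.
\end{proof}

Until the end of \S\ref{ss:kernel}, let $\mbY$ be connected. Then $x$ is elliptic with $\eta(\det x)=-1$. In particular, $\Res(x,X)\neq0$ for all $X\in G_n$ with $\eta(\det X)=1$. We put
$$\mcR(x,X)=\frac{|\det X|^n}{|\Res(x,X)|},\qquad J_i(x;k,l)=\int_H(\sfT_k^\vee*\sfT_{l-i})(y)\,\mcR(x,y\bar y)\,dy.$$

\begin{thm}\label{thm:length}
At each of its points, $\mcI(g,m)$ has length
$$\sum_{i\geq0}J_i(x;k,l)+\sum_{i\geq1}J_i(x^{-1};l,k).$$
\end{thm}

A point of $\mcI(g,m)$ consists of formal $O_E$-modules $\mbY_1,\mbY_2$ over $\mbF$ with isogenies $\alpha,\beta:\mbY_1\to\mbY_2$ of heights $k,l$. Let $N_1=\Spf R$ and $N_2$ be their deformation spaces. Conjugating the $O_E$-action on $\mbY_2$ exchanges $\alpha$ with $\beta$, and $(x,k,l)$ with $(x^{-1},l,k)$.

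In case (U), $k+l$ is odd and $\sfT_e=0$ for odd $e$. So only odd $i$ contribute in Theorem \ref{thm:length}, its statement is symmetric, and we may assume that $k$ is even. The second sum then vanishes. An isogeny of height $k$ is the $q^k$-Frobenius up to isomorphism, so $O_E$ now acts on $\Lie(\mbY_1)$ and $\Lie(\mbY_2)$ through the same homomorphism. In case (R) this holds automatically.

\subsection{A congruence relation}\label{ss:congruence}
Let $\Spf\mcA_+=N_1\times_{O_{\breve E}}N_2$ be the locus where $O_E$ acts on $\Lie(Y_1)$ and $\Lie(Y_2)$ through the same homomorphism. The ring $\mcA_+$ is regular of dimension $2n-1$. Let $\mcT$ and $\mcZ$ be the closed subschemes of $\Spec\mcA_+$ where $\alpha$ and $\beta$ lift, respectively.

Let $0\leq i\leq l$, with $i$ odd in case (U). Let $\mcC_i\subseteq\mcZ$ be the locus where $\varpi=0$ and where $\beta$ lifts to an isogeny that factors through the Frobenius $Y_1\to Y_1^{(q^i)}$.

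\begin{prop}\label{prop:congruence}
The scheme $\mcT$ is finite flat over $R$, and each $\mcC_i$ is finite flat over $R/\varpi$. The scheme $\mcZ$ is a complete intersection of dimension $n-1$, and as cycles
$$[\mcZ]=\sum_i\,[\mcC_i].$$
\end{prop}
\begin{proof}
Taking kernels identifies $\mcT$ with the scheme of $O_E$-stable finite flat subgroups of $Y_1$ of order $q^k$ such that $O_E$ acts on the Lie algebra of the quotient through the structure map. Likewise $\mcZ$ classifies those of order $q^l$ for which it acts through the conjugate of the structure map. These schemes are projective over $R$ with a single point in the closed fiber, hence finite.

Let $\mathfrak a$ be the ideal of $\mcT$ or $\mcZ$, and $\mfm$ the maximal ideal of $\mcA_+$. We use Grothendieck--Messing theory for strict modules; see \cite{HG} for dimension one in any characteristic. The obstruction to lifting the isogeny from $\mcA_+/\mathfrak a$ to $\mcA_+/\mfm\mathfrak a$ is a map from the Hodge filtration of $\mbY_1$ to $\Lie(\mbY_2)\otimes\mathfrak a/\mfm\mathfrak a$, and it is surjective by the definition of $\mathfrak a$. For $\alpha$ we work with strict $O_E$-modules, where the Hodge filtration has dimension $n-1$. For $\beta$ we work with strict $O_F$-modules. There the Hodge filtration is a submodule of a free $O_E\otimes_{O_F}\mbF$-module of rank $n$, hence has $n$ generators, and the obstruction is conjugate-linear. So $\mcT$ is defined by $n-1$ equations and $\mcZ$ by $n$ equations.

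Being finite over $R$, the scheme $\mcT$ is therefore a complete intersection of dimension $n$, and flat over $R$. The scheme $\mcC_i$ is a base change of the scheme of type $\mcT$ for $\mbY_1^{(q^i)}$ and height $l-i$, so it is finite flat over $R/\varpi$. On $\mcZ$, the derivative of $\beta$ divides $\pi^l$ and is killed by $a-\bar a$ for all $a\in O_E$. So $\varpi$ is nilpotent on $\mcZ$. Hence $\mcZ$ is a complete intersection of dimension $n-1$, all of whose components dominate $\Spec R/\varpi$.

Let $V$ be a complete discrete valuation ring over $R_{(\varpi)}$ with uniformizer $\varpi$ and algebraically closed residue field. It remains to compare lengths at the points of $\mcZ\otimes_RV$. Over $V$, the $\pi$-divisible module of $Y_1$ is an extension of $(E/O_E)^{n-1}$ by a Lubin--Tate module $Y^\circ$ for $O_E$. A point is a subgroup $A^\circ\times A^\et$ over the residue field, say with $A^\circ$ of order $q^e$. A deformation of it consists of a deformation of $A^\circ$ in $Y^\circ$ and a splitting of the induced extension of $A^\et$ by $Y^\circ/A^\circ$. The splittings form a torsor under $\Hom_{O_E}(A^\et,Y^\circ/A^\circ)$, which is finite flat of order $|A^\et|$.

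Formal $O_E$-modules of height one are rigid. So $A^\circ$ deforms within $\mcZ$ exactly as far as a conjugate-linear endomorphism of degree $q^e$ of the special fiber of $Y^\circ$ lifts. Let $O_\Delta$ be the quaternionic endomorphism ring of that special fiber. By Gross \cite[Proposition 3.3]{Gross}, the endomorphism ring of $Y^\circ$ over $V/\varpi^{a+1}$ is $O_E+\varpi^aO_\Delta$. Since $E/F$ is tame, $O_\Delta$ is the direct sum of its linear and conjugate-linear parts. So the length of $\mcZ$ at our point is $|A^\et|(e+1)/2$ in case (U), where $e$ is odd, and $|A^\et|(e+1)$ in case (R).

On the other hand, the point lies on $\mcC_i$ exactly if $i\leq e$. Within $\mcC_i$, the group $A^\circ$ has no non-trivial deformations by rigidity, so the length is $|A^\et|$. Summing over $i$ gives the claim.
\end{proof}

\subsection{Fixed points at infinite level}\label{ss:fixed}

\begin{prop}\label{prop:fixed}
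The scheme $\mcT\cap\mcC_i$ is artinian of length $J_i(x;k,l)$.
\end{prop}
\begin{proof}
Put $\Lambda=O_E^n$. We use the following facts from \cite[\S4]{Drinfeld}. For $e\geq1$, the ring $R_e$ that classifies Drinfeld structures of level $\varpi^e$ is regular and finite flat over $R_0=R$, and generically Galois with group $GL_n(O_E/\varpi^e)$. Its maximal ideal $\mfm_e$ is generated by the coordinates $\xi_\lambda$ of the torsion points, $\lambda\in\varpi^{-e}\Lambda/\Lambda$. In particular $\mfm_e\subseteq\mfm_{e+1}^2$. Moreover,
\begin{equation}\label{eq:product}
\varpi=\text{unit}\cdot\prod_{0\neq\lambda\in\varpi^{-1}\Lambda/\Lambda}\xi_\lambda.
\end{equation}
Finally, the quotient by the points of a lattice $\Lambda'\supseteq\Lambda$ inherits a Drinfeld structure for $\Lambda'$. Put $R_\infty=\bigcup R_e$.

Let $Q$ be a local $O_{\breve F}$-algebra with residue field $\mbF$ and nil maximal ideal, and let $Y$ be a deformation of $\mbY_2$ over $Q$. The $E$-vector space $\widetilde Y(Q)=\varprojlim_\varpi Y(Q)$ does not change when $Q$ is divided by a nilpotent ideal. So it is canonically independent of the deformation, and functorial for quasi-isogenies over $\mbF$. A \emph{basis} of $Y$ is an $E$-linear map $E^n\to\widetilde Y(Q)$ whose projection to $Y(Q)$ is a Drinfeld structure on $E^n/\Lambda$. This condition can be tested at any one level $e\geq1$. The same terminology applies to $\mbY_1$.

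\emph{Step 1: Two deformations with a common basis are equal} (compare \cite{Wein}). Let $f,f':R_\infty\to Q$ be the classifying $O_{\breve F}$-algebra maps, here for the tower of $\mbY_2$. Let $\mathfrak b$ be the ideal generated by $(f-f')(R)$, which is finitely generated. Modulo $\mathfrak b$ the deformations agree, hence so do their level structures. Thus $f\equiv f'$ mod $\mathfrak b$ on all of $R_\infty$, and $f-f'$ maps $\mfm_2^2$ into $\mfm_Q\mathfrak b$. Since $R\subseteq O_{\breve F}+\mfm_2^2$, we get $\mathfrak b=\mfm_Q\mathfrak b$, so $\mathfrak b=0$.

\emph{Step 2: Splitting the correspondences.} Let $t$ be the universal basis of $Y_1$, and let $\sigma$ be the conjugation on $E^n$. For $h$ in the support of $\sfT_k$, let $Y_h=Y_1/t(h^{-1}\Lambda)$. Through $\alpha$ it is a deformation of $\mbY_2$, with basis $\alpha th^{-1}$. For $h'$ in the support of $\sfT_{l-i}$, consider modulo $\varpi$ the module
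$$Y'_{h'}=\big(Y_1/t(h'^{-1}\Lambda)\big)^{(q^i)}$$
with the conjugate $O_E$-action. Through $\beta$ it is a deformation of $\mbY_2$, with basis
$$t'=\beta\,t\,h'^{-1}\sigma.$$

Let $M$ be large. The $Y_h$, with $h$ taken modulo $K_E$ on the left, are sections of $\mcT\otimes_RR_M$ that enumerate its generic fiber. So they form a full set of sections, and their graphs sum to the fundamental cycle after any base change. In the same way, the graphs of the $Y'_{h'}$ sum to the cycle of $\mcC_i\otimes_RR_M$. All these schemes are Cohen--Macaulay, and $\mcA_+\otimes_RR_M$ is regular. So the lengths of artinian intersections only depend on the cycles. Let
$$W_{h,h'}=\{\varpi=0,\ Y_h=Y'_{h'}\}\subseteq\Spec R_M.$$
If all $W_{h,h'}$ are artinian, then so is $\mcT\cap\mcC_i$, and
\begin{equation}\label{eq:sumW}
\len(\mcT\cap\mcC_i)=\sum_{h,h'}\frac{\len(W_{h,h'})}{[R_M:R]}.
\end{equation}

\emph{Step 3: Another description of $W=W_{h,h'}$.} Let $Q_a=R_\infty/\mfm_0^aR_\infty$. The element $t'$ is defined over $Q_a$, not only modulo $\varpi$. We claim that over $Q_a$, the scheme $W$ is the locus $\Spec Q$ where $t'$ is a basis of $Y_h$. By Step 1, this holds modulo $\varpi$. It remains to show that $\varpi=0$ in $Q$.

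Let $i>0$. Let $\xi_\lambda$ be the coordinates of the $\varpi$-torsion points of $t'$ on $Y_h$, and $\xi'_\lambda$ those of the corresponding points on $Y_1/t(h'^{-1}\Lambda)$. Modulo $\varpi$ we have $Y_h=Y'_{h'}$, so $\xi_\lambda\equiv\text{unit}\cdot(\xi'_\lambda)^{q^i}$. Both families satisfy \eqref{eq:product}, and the product has at least two factors because the residue field of $E$ is not $\mbF_2$. Hence $\varpi\in\varpi^{q^i}Q+\varpi\mfm_Q$, which forces $\varpi=0$.

If $i=0$, then we are in case (R), and $Y'_{h'}$ is defined over all of $Q$. By Step 1 it equals $Y_h$. Comparing the actions on the Lie algebras gives $\varpi=-\varpi$, so again $\varpi=0$.

\emph{Step 4: The length of $W$.} Fix a large level $e$. Let $D\subseteq Y_h^n$ be the scheme of Drinfeld structures of level $\varpi^e$ over $R_M$. It is finite flat, and its cycle is the sum of the sections $P_\kappa$ defined by the bases $\alpha th^{-1}\kappa$, for $\kappa\in K_E$ modulo $\varpi^e$. For $M$ large in terms of $a$ and $e$, the values of $t'$ on the standard basis of $\varpi^{-e}\Lambda$ form a point of $Y_h^n(R_M/\mfm_0^a)$. Lift it arbitrarily to $P\in Y_h^n(R_M)$. By Step 3, $P^{-1}(D)$ and $W$ agree modulo $\mfm_0^a$.

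We compute the locus $\{P=P_\kappa\}$. Choose $c\geq1$ such that $Y_h$ is defined over $R_c$. For $\iota=1,2$, let $\mbT_\iota=\Hom_{O_E}(E^n/\Lambda,\mbY_\iota)$ be the Tate module of $\mbY_\iota^n$, viewed as a scheme. Modulo $\mfm_c$, both $Y_1$ and $Y_h$ are constant, and $t$ identifies $\Spec R_\infty/\mfm_cR_\infty$ with $\varpi^c\mbT_1$. There the equation $P=P_\kappa$ reads $\theta_\kappa(t)\in\varpi^e\mbT_2$, where
$$\theta_\kappa(t)=\alpha th^{-1}\kappa-\beta th'^{-1}\sigma=\alpha\,\big(t-z\,t\,(y\sigma)^{-1}\big)\,h^{-1}\kappa,\qquad y=h^{-1}\kappa\bar h'.$$
The degrees of $\alpha$ and $h^{-1}\kappa$ on $n$-tuples are $q^{nk}$ and $q^{-nk}$. So by Lemma \ref{lem:degree}, $\theta_\kappa$ is a quasi-isogeny of degree $\mcR(x,y\bar y)$.

The $\theta_\kappa$ form a compact family. So we may take $e$ so large that $\deg\theta_\kappa$ only depends on $\kappa$ modulo $\varpi^e$, and that $\theta_\kappa^{-1}(\varpi^e\mbT_2)\subseteq\varpi^{c+1}\mbT_1$. The ideal $\mathfrak a$ of $\{P=P_\kappa\}$ then satisfies $\mfm_{c+1}\subseteq\mathfrak a+\mfm_cR_M\subseteq\mathfrak a+\mfm_{c+1}^2R_M$. By Nakayama's lemma it contains $\mfm_{c+1}$. So the entire locus is the subgroup $\theta_\kappa^{-1}(\varpi^e\mbT_2)$, whose index in $\mbT_1$ is $|M_n(O_E/\varpi^e)|/\deg\theta_\kappa$. Therefore
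$$\frac{\len\{P=P_\kappa\}}{[R_M:R]}=\frac{|M_n(O_E/\varpi^M)|}{|GL_n(O_E/\varpi^M)|}\cdot\frac{\deg\theta_\kappa}{|M_n(O_E/\varpi^e)|}=\frac{\deg\theta_\kappa}{|GL_n(O_E/\varpi^e)|}.$$
Since $D$ is Cohen--Macaulay and $P$ is a regular immersion, $P^{-1}(D)$ is artinian of length $[R_M:R]\int_{K_E}\deg\theta_\kappa\,d\kappa$.

In particular, the length of $W$ modulo $\mfm_0^a$, divided by $[R_M:R]$, is bounded independently of $a$. So $W$ is artinian. For large $a$, Nakayama's lemma then gives $P^{-1}(D)=W$. Summing over $h$ and $h'$ in \eqref{eq:sumW} produces the measure $(\sfT_k^\vee*\sfT_{l-i})(y)\,dy$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
By Propositions \ref{prop:congruence} and \ref{prop:fixed}, $\mcT\cap\mcZ$ is artinian of length $\sum_iJ_i(x;k,l)$. In case (U), this scheme is the local ring of $\mcI(g,m)$, and we are done.

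In case (R), write $N_1\times_{O_{\breve F}}N_2=\Spf\mcA$, and let $\varpi_1,\varpi_2\in\mcA$ be the actions of $\varpi$ on the two Lie algebras. Then $\varpi_1^2=\varpi_2^2$. Put $\mcA_\pm=\mcA/(\varpi_1\mp\varpi_2)$. Everything above applies to $\mcA_-$ with $\alpha$ and $\beta$ exchanged. Let $S_\alpha$ and $S_\beta$ be the quotients of $\mcA$ over which $\alpha$ and $\beta$ lift, let $S=S_\alpha\otimes_\mcA S_\beta$, and indicate base change to $\mcA_\pm$ by an index. We know that
$$\len S_+=\sum_{i\geq0}J_i(x;k,l),\qquad\len S_-=\sum_{i\geq0}J_i(x^{-1};l,k),\qquad\len S_-/\varpi_1=J_0(x^{-1};l,k).$$
It suffices to prove that $(\varpi_1-\varpi_2)S$ maps injectively to $S_-$, since its image is $\varpi_1S_-$.

Put $\mathfrak c=(\varpi_1-\varpi_2)S_\alpha$, which is an $\mcA_-$-module. If $(\varpi_1+\varpi_2)a\in\mathfrak c$ for some $a\in S_\alpha$, then $a\in\mathfrak c$, because $S_{\alpha,+}=\mathcal O_\mcT$ has no $\varpi_1$-torsion. In that case $(\varpi_1+\varpi_2)a=0$. So there is an exact sequence of $\mcA_-$-modules
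$$0\longrightarrow\mathfrak c\longrightarrow S_{\alpha,-}\longrightarrow\mathcal O_\mcT/\varpi_1\longrightarrow0.$$
The modules $\mathcal O_\mcT/\varpi_1$ and $S_{\beta,-}$ are Cohen--Macaulay of dimensions $n-1$ and $n$, and their tensor product has finite length. So their higher Tor groups over $\mcA_-$ vanish, and $\mathfrak c\otimes S_{\beta,-}\to S_-$ is injective. This map factors through the surjection $\mathfrak c\otimes S_{\beta,-}\to(\varpi_1-\varpi_2)S$, which proves the claim.
\end{proof}

\subsection{The resultant as a kernel}\label{ss:kernel}
For relevant $\tau=\chi_1\times\dots\times\chi_n$, put
$$c_0(\tau)=-r(\tau),\qquad c_i(\tau)=q^{i(n-1)/2}\sum_{\chi_a\text{ unramified}}\chi_a(\pi)^i\quad(i\geq1).$$
These are regular functions of the cuspidal support. So they are the eigenvalues of elements $c_i$ of the Bernstein center of $G_n$. Let $f_L$ be the residue degree of the field $L=F[x]$.

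\begin{prop}\label{prop:kernel}
Let $i\geq0$. Let $\phi\in C_c^\infty(G_n)$ be supported where $v(\det)=v(\det x)-i$ and $\eta(\det)=1$, and assume that $\tau(\phi)=0$ unless $\tau$ is relevant. Then
$$\int_{G_n}\phi(X)\,\mcR(x,X)\,dX=f_L^{-1}\Orb(x,c_i*\phi).$$
\end{prop}
\begin{proof}
Write $\mathfrak o=M_n(O_F)$, and let $d^+$ denote the additive measure with $\mathrm{vol}(\mathfrak o)=1$. Put $\widehat\phi(\xi)=\int\phi(X)\psi(\tr\xi X)\,d^+X$. Let $\phi_d$ be the Schwartz function with Fourier transform $\widehat\phi\cdot1_{v(\det)=d}$; it is zero for $d\ll0$.

Both sides of the proposition are locally constant in $x$. So we may average them against a function $\rho$ of integral $1$ that is supported in a small compact open neighborhood of $x$. Put
$$P_d(U)=\int\rho(x')\,\phi_d(Ux'U^{-1})\,d^+x'=\int_{v(\det\xi)=d}\widehat\phi(\xi)\,\widehat\rho(-U^{-1}\xi U)\,d^+\xi.$$
Since $\phi$ vanishes on the conjugates of these $x'$, we have $\sum_dP_d(U)=0$ for every $U\in G_n$.

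\emph{Step 1: Estimates.} Let $\pi^{-c}\mathfrak o$ contain the supports of $\widehat\phi$ and $\widehat\rho$. For $A=\diag(\pi^{a_1},\ldots,\pi^{a_n})$ with $a_1\geq\dots\geq a_n$, the lattice $\pi^{-c}(\mathfrak o\cap A^{-1}\mathfrak oA)$ has volume $O(\mathrm{vol}(KAK)^{-1})$. On this lattice, the diagonal entries of $\xi$ are uniformly distributed in $\pi^{-c}O_F$, independently of each other and of the remaining entries.

The condition $\xi A^{-1}\in\mathfrak o$ implies $v(\xi_{11})\geq a_1$, so it has probability $O(q^{-a_1})$. For given $a_1$ and $N$, there are polynomially many $A$ with $v(\det A)\geq-N$. Hence
\begin{equation}\label{eq:conv1}
\int_{v(\det A)\geq-N}\int_{\xi A^{-1}\in\mathfrak o}|\widehat\phi(\xi)\,\widehat\rho(-A\xi A^{-1})|\,d^+\xi\,dA<\infty.
\end{equation}

The condition $v(\det\xi)\geq d$ has probability $O(q^{-d/n})$. Indeed, one of the $n$ successive quotients of the leading principal minors must have valuation at least $d/n$, and the $a$-th quotient is $\xi_{aa}$ plus a function of the other entries. So the integral of $|P_d|$ over any double coset $KUK$ is $O(q^{-d/n})$.

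Let $\mathcal U$ be the set of $U\in G_n\cap\mathfrak o$ with $U\notin\pi\mathfrak o$, a fundamental domain for $\pi^\mbZ$. We claim that if $U\in\mathcal U$ and $P_d(U)\neq0$, then $v(\det U)=O(1+|d|)$. The function $\phi_d$ is supported in $\pi^{-b}\mathfrak o$ with $0\leq b=O(1+|d|)$. So the lattice $\Lambda'=U^{-1}O_F^n$ satisfies $x'\Lambda'\subseteq\pi^{-b}\Lambda'$ for some $x'$ in the support of $\rho$. Rescale $\Lambda'$ so that it lies in $O_F^n$ and contains a primitive vector $\omega$. As $x'$ is elliptic, $\omega,x'\omega,\ldots,x'^{n-1}\omega$ span a lattice, and by compactness this lattice contains a fixed multiple of $O_F^n$. So $\Lambda'\supseteq\pi^{(n-1)b+O(1)}O_F^n$, which is the claim. It follows that
\begin{equation}\label{eq:conv2}
\sum_d\int_{\mathcal U}\big(1+|d|+v(\det U)\big)\,|P_d(U)|\,dU<\infty.
\end{equation}

\emph{Step 2: Unfolding.} The map $A\mapsto x'A-AX$ has determinant $\pm\Res(x',X)$. So $|\Res(x',X)|^{-1}$ is the additive volume of $\{A\mid x'A-AX\in\mathfrak o\}$. These sets are uniformly bounded, so $v(\det A)\geq-N$ on them for all large $N$. For fixed invertible $A$, Fourier inversion gives
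$$\int_{A^{-1}x'A+A^{-1}\mathfrak o}\phi(X)\,d^+X=|\det A|^{-n}\int_{\xi A^{-1}\in\mathfrak o}\widehat\phi(\xi)\,\psi(-\tr\xi A^{-1}x'A)\,d^+\xi.$$
The Haar measure $dX$ is a constant times $|\det X|^{-n}d^+X$, and the constant cancels against the one for $A$. So the left hand side $J$ of the proposition is the integral \eqref{eq:conv1} without absolute values.

By \eqref{eq:conv1}, we may integrate over $A$ first and substitute $\xi A^{-1}=\pi^aU$ with $a\geq0$ and $U\in\mathcal U$. This yields
$$J=\sum_d\int_{\mathcal U}P_d(U)\cdot\#\{a\geq0\mid na\leq d+N-v(\det U)\}\,dU.$$
Average this over $N,N+1,\ldots,N+n-1$. The counting factor becomes $\frac1n\max(0,\,d+N+n-v(\det U))$. As $\sum_dP_d(U)=0$, we may replace it by $\frac1n\max(v(\det U)-N-n,\,d)$. Letting $N\to\infty$ and using \eqref{eq:conv2}, we obtain
\begin{equation}\label{eq:unfold}
J=\frac1n\int_{\mathcal U}\int\rho(x')\,\phi^\sharp(Ux'U^{-1})\,d^+x'\,dU,\qquad\phi^\sharp:=\sum_dd\,\phi_d.
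\end{equation}
The last series converges in $L^2(M_n(F))$ because $v(\det)$ is locally square integrable.

\emph{Step 3: The function $\phi^\sharp$.} Put $e=v(\det x)-i$. For a Schwartz function $\Phi$, let $\tau(\Phi;w)=\int\Phi(X)\tau(X)w^{v(\det X)}\,dX$. The functional equation \cite[Theorem 3.3]{GJ} reads
$${}^t\tau^\vee(\widehat\Phi;q^{-n}/w)=\gamma(\tau,w)\,\tau(\Phi;w).$$
Since $\tau$ is tempered, both integrals converge on the circle $|w|_\mbC=q^{-n/2}$, where $\gamma$ has no zeros or poles. Apply this to $\phi$ and to $\phi_d$. We see that $\gamma(\tau,w)\tau(\phi_d;w)$ is the term of degree $-d$ in the Laurent expansion of $\gamma(\tau,w)w^e\tau(\phi)$ on the circle. Therefore
$$\sum_dd\,\tau(\phi_d;w)=\Big(-e-w\frac{\partial_w\gamma(\tau,w)}{\gamma(\tau,w)}\Big)\,w^e\,\tau(\phi).$$
For relevant $\tau$, the factor $\gamma(\tau,w)$ is a constant times $w^{r(\tau)}Z(\tau^\vee,q^{-n}/w)/Z(\tau,w)$. So the coefficient of $w^i$ in $-w\,\partial_w\gamma/\gamma$ is $c_i(\tau)$.

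By the Plancherel theorem for $G_n$, the restriction of $\phi^\sharp$ to the set $v(\det)=v(\det x)$ is thus $c_i*\phi$ if $i>0$, and $c_0*\phi-e\phi$ if $i=0$. The term $e\phi$ does not contribute to \eqref{eq:unfold}. Since $L^\times/\pi^\mbZ$ has volume $n/f_L$, the proposition follows.
\end{proof}

\begin{cor}\label{cor:connected}
If $\mbY$ is connected, then $\frac{d}{ds}\big\vert_{s=0}O_k(x,s)=\Int(g,m)\log(q)$.
\end{cor}
\begin{proof}
Both sides vanish unless $k,l\geq0$. By \eqref{eq:trace}, the derivative of $\phi_{k,l}(s)$ at $0$, divided by $\log(q)$, has trace
$$\sum_{i\geq0}\big(c_i(\tau)-c_i(\eta\tau)\big)\tr\tau(\phi_{k,l-i})+\sum_{i\geq1}\big(c_i(\tau^\vee)-c_i(\eta\tau^\vee)\big)\tr\tau^\vee(\phi_{l,k-i}).$$
Let $\phi$ be the restriction of $\phi_{k,l-i}$ to the set $\eta(\det)=1$. By \eqref{eq:trace}, it has the same traces as $\phi_{k,l-i}$. The $i$-th term of the first sum is therefore the trace of $(1-\eta\circ\det)\cdot(c_i*\phi)$. The orbital integral of this function at $x$ is $2\Orb(x,c_i*\phi)$, which equals $2f_LJ_i(x;k,l)$ by Proposition \ref{prop:kernel}, \eqref{eq:weyl} and \eqref{eq:assoc}. After inversion on $G_n$, the same argument shows that the $i$-th term of the second sum contributes $2f_LJ_i(x^{-1};l,k)$.

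On the geometric side, $\mcN$ has one point for each value in $\mbZ$ of the height of the framing. By \eqref{eq:I}, the same holds for $\mcI(g,m)$ and the framing of $Y$. A uniformizer of $L$ has height $2f_L$, so $\Gamma\backslash\mcI(g,m)$ has $2f_L$ points. Now apply Theorem \ref{thm:length}.
\end{proof}

\subsection{Factorization of $\Int(g,m)$}\label{ss:factor}
Let $\mbY$ be arbitrary again. Let $n_1,n_2$ be the $O_E$-heights of $\mbY^\circ,\mbY^\et$, and let $x=(x_1,x_2)$ be the corresponding decomposition. Let $\Int_{k_1}(g^\circ)$ be the length, modulo the uniformizer of $F[x_1]$, of the locus \eqref{eq:I} for $\mbY^\circ$ on which $\alpha^\circ$ has height $k_1$. The following argument is the fibration argument of \cite{LM1}.

\begin{prop}\label{prop:factor}
If $n_2>0$, then
$$\Int(g,m)=|\Res(x_1,x_2)|^{-1}\sum_{k_1+k_2=k}q^{n_2k_1+n_1k_2}\,\Int_{k_1}(g^\circ)\,O_{k_2}(x_2,0).$$
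\end{prop}
\begin{proof}
By Serre--Tate theory, a point of $\mcN$ over an artinian local ring is a triple $(Y^\circ,\Lambda,\varepsilon)$. Here $Y^\circ$ is a point of the space for $\mbY^\circ$, $\Lambda$ is an $O_E$-lattice in the rational Tate module of $\mbY^\et$, and $\varepsilon\in\Hom_{O_E}(\Lambda,Y^\circ)$ is the extension class. The quasi-isogeny $\alpha$ lifts to a homomorphism between two such points if and only if $\alpha^\circ$ lifts, $\alpha^\et\Lambda\subseteq\Lambda'$, and $\alpha^\circ\varepsilon=\varepsilon'\alpha^\et$. The same holds for $\beta$.

Fix the heights $k_1,k_2$ of $\alpha^\circ,\alpha^\et$. Write $z^\et=y\sigma$ in some basis, and put $l_2=k_2+v(\det x_2)$. Modulo $\Gamma$, the number of pairs $(\Lambda,\Lambda')$ that satisfy the two lattice conditions is $\Orb^\sigma(y,\sfT_{k_2}^\vee*\sfT_{l_2})$. By \eqref{eq:assoc}, this equals $O_{k_2}(x_2,0)$.

For each such pair, the fiber of $\mcI(g,m)$ over the locus for $\mbY^\circ$ is the kernel of the homomorphism of $\pi$-divisible modules
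$$(\varepsilon,\varepsilon')\longmapsto(\alpha^\circ\varepsilon-\varepsilon'\alpha^\et,\ \beta^\circ\varepsilon-\varepsilon'\beta^\et).$$
Eliminate $\varepsilon'$ up to isogeny. The map $\varepsilon'\mapsto\varepsilon'\alpha^\et$ has degree $q^{n_1k_2}$. The remaining map $\varepsilon\mapsto\alpha^\circ(z^\circ\varepsilon-\varepsilon z^\et)$ has degree $q^{n_2k_1}|\Res(x_1,x_2)|^{-1}$ by Lemma \ref{lem:degree}, because $\varepsilon\mapsto\varepsilon z^\et$ has degree $|\det x_2|^{-n_1}$. So the homomorphism is an isogeny, and its kernel is finite flat of order the product of these two degrees.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Finiteness follows from Theorem \ref{thm:length} and Proposition \ref{prop:factor}. Let $(x,k,l)$ be attached to $\Inv(\gamma)$ and $m$, so that $\Orb(\gamma,f'_m,s)=O_k(x,s)$. If $\gamma$ matches no element of any $G_\mbY$, then $\ord(x)\neq1$ by Lemma \ref{lem:match}, and the derivative vanishes by Lemma \ref{lem:vanishing}.

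Suppose that $\gamma$ matches $g\in G_\mbY$. If $\mbY$ is connected, the claim is Corollary \ref{cor:connected}. Otherwise we differentiate \eqref{eq:descent}. Since $\eta(\det x_1)=-1$, we have $O_{k_1}(x_1,0)=0$ for all $k_1$. By Corollary \ref{cor:connected}, the derivative of $O_{k_1}(x_1,s)$ is $\Int_{k_1}(g^\circ)\log(q)$. Comparing with Proposition \ref{prop:factor} gives $\del(\gamma,f'_m)=\Int(g,m)\log(q)$.\qed

\begin{proof}[Proof of Corollary \ref{cor:HM}]
Take case (U) and $m=0$. Then $f'_0$ is the indicator function of the parahoric subgroup used in \cite{HM}. On its support the blocks $a$ and $d$ lie in $K$, so $\Omega_s$ is $q^{-ns}$ times the transfer factor of \cite{HM}. Hence $\Orb(\gamma,f'_0,s)$ is the integral denoted by $\Orb(\gamma,f'_{1/2},s)$ there.

If \eqref{eq:g} lifts to an isomorphism, with inverse given by $\alpha'$ and $\beta'$, then $\alpha'\alpha=1-\pi\beta'\beta$. So $\alpha$ is an isomorphism, and $Y$ and $Y'$ lie in the same one of the two parts of $\mcN$. These parts are distinguished by the parity of the height of the framing of $Y^\circ$. By Theorem \ref{thm:length} and the proof of Proposition \ref{prop:factor}, they contribute equally. So $\Int(g,0)$ is twice the intersection number of \cite{HM}, and Theorem \ref{thm:main} becomes the conjectured identity.
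\end{proof}

\end{document}
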